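\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cy}[theorem]{Corollary}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title{JSJ Decompositions in Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kharlampovich and Myasnikov proved that Grushko decompositions and cyclic [abelian] JSJ decompositions of finitely generated fully residually free groups are computable. We compute them from a finite presentation in singly exponential time. The algorithm applies to every finitely presented torsion-free CSA group in which one can find the relations among commuting elements. It rests on an a priori exponential bound for acylindrical splittings of finitely presented groups. The same argument shows that a solvable system of equations over a free group has a solution of singly exponential length. Hence the Diophantine problem in a non-abelian free group is NP-complete.
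\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{JSJ decompositions: existence, algorithms and cost}

A JSJ decomposition of a group describes all its splittings over a given class of subgroups. Rips and Sela \cite{RS} constructed one for cyclic splittings of finitely presented groups, and Guirardel and Levitt \cite{GL} gave the general definition used here. Kharlampovich and Myasnikov \cite{KM} showed how to compute Grushko and cyclic [abelian] JSJ decompositions of a finitely generated fully residually free group, modulo finitely many finitely generated subgroups. Their tool is an elimination process descending from Makanin's algorithm \cite{Ma}.

Algorithms for various JSJ decompositions were later found for toral relatively hyperbolic groups \cite{DG}, for hyperbolic groups with torsion \cite{DGu,Ba}, and for further relatively hyperbolic groups \cite{DT}. The work closest to ours is due to Touikan \cite{To}. Given a finitely presented group without involutions and a solution to its word problem, he lists the one-edge geometric $k$-acylindrical splittings up to automorphism, and so finds a Grushko decomposition.

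These algorithms come without bounds on the running time. The bounds we know of concern special classes. Suraj Krishna \cite{Su} obtained doubly exponential time for certain graphs of free groups, and for free groups modulo cyclic subgroups. Gardam, Kielak and Logan \cite{GKL} gave fast algorithms for classes of two-generator one-relator groups.

\subsection*{Main ideas: folding and replacing}

Let a finitely presented group act on an acylindrical tree. After applying an automorphism, we may assume that the generators do not run along any axis for more than exponentially many periods. This is an analogue of the bound on the exponent of periodicity for word equations \cite{KP}.

We then eliminate the cancellation in the relators by Stallings folds \cite{St}, always folding as far as possible from the end of the cancellation. Related processes appear in the work of Delzant \cite{De} and Plandowski \cite{Pl}. The number of folds is not bounded. However, all intermediate presentations have at most exponential length, and only linearly many folds lower the rank of the underlying graph.

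Between two such folds, the process is an automorphism of a free group that takes one tuple of relators to another. We discard this automorphism and use a short one with the same effect on the relators. The existence of a short one is a quantitative form of Whitehead's problem. To prove it, we observe that Guirardel's core \cite{Gu} of the two relevant trees is a surface outside a small subgraph. On that surface we apply the untangling theorem of Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW}.

\subsection*{Main results and organization of the paper}

Below, $\cH$ is a finite family of subgroups of a finitely presented group $G$, and $n$ is the total length of the presentation and of the words generating these subgroups. All implied constants, and all polynomials written $\poly$, are absolute.

\begin{maintheorem}\label{main}
There is an algorithm which, given a presentation of a finitely generated fully residually free group $G$ and a family $\cH$, finds in time $2^{\poly(n)}$ a Grushko decomposition of $G$ and a cyclic {\rm[}abelian{\rm]} JSJ decomposition of each freely indecomposable factor, all modulo $\cH$. It returns finite presentations of the vertex and edge groups, and expresses their generators in the given generators of $G$.
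\end{maintheorem}

Section \ref{s:prelim} fixes notation, and Section \ref{s:aut} treats automorphisms of free groups. Sections \ref{s:per} and \ref{s:fold} describe the process. In Section \ref{s:free} we bound acylindrical splittings of any finitely presented group without involutions, with no assumption on the word problem (Theorem \ref{short}). This gives an exponential version of Touikan's Grushko algorithm (Theorem \ref{grushko}).

The \emph{relation problem} in $G$ asks, for pairwise commuting $g_1,\dots,g_s$, for generators of the lattice $\{p\in\mathbb Z^s: \prod g_i^{p_i}=1\}$. Its case $s=1$ contains the word problem. In Section \ref{s:jsj} we prove the following.

\medskip
\textsc{Theorem \ref{jsj}.} \emph{Let $G$ be a finitely presented torsion-free CSA group, freely indecomposable modulo $\cH$. Then $G$ has a cyclic {\rm[}abelian{\rm]} JSJ tree modulo $\cH$ in which every generator moves some fixed vertex by at most $2^{\poly(n)}$. With an oracle for the relation problem, a JSJ decomposition can be computed in time polynomial in $2^{\poly(n)}$ and in the length of the oracle's answers.}
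\medskip

An exponential bound on the tree is unavoidable. If a generator $x_0$ is hyperbolic in the JSJ trees, add generators $x_{i+1}=x_i^2$ for $0\leqslant i<s$. Then $x_s$ moves every vertex by at least $2^s$.

In Section \ref{s:frf} we solve the relation problem in fully residually free groups and deduce Theorem \ref{main}. Section \ref{s:eq} contains an application to equations.

\medskip
\textsc{Theorem \ref{eq}.} \emph{A solvable system of equations of total length $n$ over a finitely generated free group has a solution of length $2^{O(n^3)}$. The Diophantine problem in a non-abelian free group of finite rank is NP-complete.}
\medskip

The best upper bound we know of in the literature is PSPACE \cite{DGH}. Theorem \ref{eq} is the free group case of a conjecture of Plandowski and Rytter \cite{PR} on word equations. Our replacement of automorphisms does not preserve positivity, so it does not settle the case of free monoids.

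We do not know whether Theorem \ref{main} holds with polynomial time. There is also a difference of convention with \cite{KM}, where non-cyclic abelian subgroups are required to be elliptic. The two conventions give the same non-abelian vertex groups \cite[Theorem 9.5]{GL}. Passing from ours to theirs involves conjugacy problems, for which we claim no time bound.

\section{Preliminaries}\label{s:prelim}

\subsection{Splittings}
Groups act on simplicial trees without inversions, and not necessarily minimally. We write $\ell(g)$ for translation length. A tree is \emph{modulo $\cH$} if the members of $\cH$ are elliptic in it. A tree \emph{dominates} another if its vertex groups are elliptic in the other. A \emph{free splitting} is a tree with trivial edge groups; it is \emph{non-trivial} if there is no global fixed vertex. If there is no non-trivial free splitting modulo $\cH$, the group is \emph{freely indecomposable modulo $\cH$}.

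For $k\geqslant1$, a tree is \emph{$k$-acylindrical} if only the identity fixes pointwise a segment of length greater than $k$. For an automorphism $\theta$, we denote by $T^\theta$ the tree $T$ on which $g$ acts as $\theta(g)$. The \emph{displacement} of $T$ with respect to a generating set $X$ is
\[ \|T\|_X=\min_v\max_{x\in X}d(v,xv).\]

Let $\cA$ be the class of cyclic [abelian] subgroups. An \emph{$\cA$-tree} is a tree modulo $\cH$ with edge groups in $\cA$. An element or subgroup is \emph{universally elliptic} if it is elliptic in all $\cA$-trees. A \emph{JSJ tree} is an $\cA$-tree with universally elliptic edge groups which dominates every other such tree.

\subsection{Presentations and complexes}
Let $\pi=\langle X\mid R\rangle$ and $\cH=\{H_1,\dots,H_q\}$ be an input of length $n$. After adding $O(n)$ generators, we may assume that all relators have length three (they need not be reduced), and that $H_i$ is generated by a subset $X_i\subseteq X$.

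Take the presentation complex, with vertex $o_0$. For each $i$ add a vertex $o_i$ and an edge from $o_0$ to $o_i$. For each $x\in X_i$ add a loop at $o_i$, and a square, divided into two triangles, that makes this loop homotopic to $x$. These loops are called \emph{marked}. The resulting complex $K$ has fundamental group $\pi$ and $O(n)$ cells. Let $m$ be the number of its triangles.

Let $\rho:\pi\to G$ be a homomorphism and $T$ a $G$-tree. A \emph{map} $f$ of $K$ to $T$ is a $\rho$-equivariant map from the vertices of the universal cover $\tilde K$ to the vertices of $T$. It sends each edge $\varepsilon$ to a geodesic $f(\varepsilon)$, of length $|\varepsilon|$, and each triangle to a possibly degenerate tripod. The \emph{weight} of $f$ is the sum of the lengths of the edges of $K$.

\subsection{Patterns}\label{ss:pat}
A \emph{pattern} \cite{Du} is a two-sided graph in $K$ that misses the vertices and meets each triangle in disjoint arcs joining different sides. Its components are \emph{tracks}. It is determined by the numbers of its points on the edges, whose sum is its \emph{weight}. The lifts of the tracks to $\tilde K$ are the edges of the \emph{dual tree}. This tree is modulo $\cH$ if the pattern misses the marked loops.

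The edge and vertex groups are the images in $\pi$ of the fundamental groups of the tracks and of the components $K_v$ of $K$ cut along the pattern. Generators for them can be written down in time polynomial in $n$ and the weight. Moreover,
\begin{equation}\label{vertex}
\pi_v=\pi_1K_v\big/\big\langle\!\big\langle \ker(\pi_1\sigma\to\pi):\ \sigma\text{ bounds }K_v\big\rangle\!\big\rangle .
\end{equation}
Indeed, these quotients and the images of the groups $\pi_1\sigma$ form a graph of groups with injective boundary maps and fundamental group $\pi$.

Let $T$ be a $\pi$-tree modulo $\cH$ with $\|T\|_X\leqslant N$. Each $H_i$ fixes a vertex within distance $N$ of a vertex realizing the displacement. So there is a map of weight $O(nN)$ for which the marked loops have length zero. Pulling back midpoints of edges gives a pattern of the same weight. Its dual tree, the \emph{resolution} of $T$, maps equivariantly to $T$, taking edges to edges.

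\section{Automorphisms of free groups}\label{s:aut}

For a homomorphism $\varphi$ between free groups with given bases, let $|\varphi|$ be the greatest length of the image of a basis element. The fundamental group of a graph is given the basis of edges outside a maximal tree. We disregard base points.

\begin{theorem}\label{white}
Let $(w_i)$ and $(w_i')$ be tuples of cyclic words, of total length at most $S$, in a free group of rank $r\geqslant1$. If an automorphism takes each $w_i$ to a conjugate of $w_i'$, then so does an automorphism $\varphi$ with $|\varphi|\leqslant(S+r+1)^{O(r)}$.
\end{theorem}

We first bound inverses. For outer automorphisms in fixed rank, a polynomial bound is proved in \cite{LSV}; we need the exponent to be linear in $r$. The argument is modelled on the bound for the degree of the inverse of a polynomial automorphism \cite{BCW}. We use B\'ezout's inequality \cite{He}: if an affine variety is defined by equations of degree at most $N$ in $s$ variables, then the degrees of its components sum to at most $N^s$, and linear projection does not increase this sum.

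\begin{lemma}\label{inverse}
If $\varphi\in\operatorname{Aut}(F_r)$ and $|\varphi|\leqslant N$, where $N\geqslant2$, then $|\varphi^{-1}|\leqslant N^{4r+2}$.
\end{lemma}

\begin{proof}
Choose $2r$ distinct lines in $\mathbb C^2$ and group them in pairs. Let $E_i,E_i'$ be the complementary projections defined by the $i$th pair. Define $\gamma_t:F_r\to SL_2(\mathbb C)$ by $x_i\mapsto tE_i+t^{-1}E_i'$. If $w$ is reduced of length $l\geqslant1$, the coefficient of $t^l$ in $\gamma_t(w)$ is a product of projections in which $E_i$ and $E_i'$ are never adjacent. It is therefore non-zero. So some entry of $\gamma_t(w)$ takes a generic value $c$ at finitely many points $t$, and at no fewer than $l$.

Take $w=\varphi^{-1}(x_j)$. Consider the following equations in $t,t'$ and matrices $Y_1,\dots,Y_r$:
\[tt'=1,\qquad \det Y_i=1,\qquad \varphi(x_i)(Y_1,\dots,Y_r)=tE_i+t'E_i',\]
together with the condition that the chosen entry of $Y_j$ equals $c$. With inverses written as adjugates, they have degree at most $N$ in $4r+2$ variables. They force $Y_i=\gamma_t(\varphi^{-1}(x_i))$. So the number of solutions is finite and at least $l$, and $l\leqslant N^{4r+2}$.
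\end{proof}

Consider a family of immersed loops in a finite graph $\Delta$. The \emph{Whitehead graph} of a vertex $v$ has a vertex for each direction at $v$, and an edge for each passage of a loop through $v$. Call the family \emph{irreducible} if it crosses every edge and all Whitehead graphs are connected and have no cut vertex. By Whitehead's lemma (\cite{Wh}; see \cite{Wi} for graphs), the fundamental group of each component of $\Delta$ is then freely indecomposable modulo the loops in it.

We shall use the following theorem of \cite{MSTW}. \emph{Given two systems of at most $s$ disjoint properly embedded arcs in a compact surface, orientable or not, there is a homeomorphism fixing the boundary pointwise after which the second system crosses the first $O(s^4)$ times. The constant does not depend on the genus or the number of boundary components.}

\begin{lemma}\label{core}
Let $(w_i)$ and $(w_i')$ be irreducible families, of total length at most $S$, in connected graphs $\Delta$ and $\Delta'$. If an isomorphism $\pi_1\Delta\to\pi_1\Delta'$ takes each $w_i$ to a conjugate of $w_i'$, then so does an isomorphism $\varphi$ with $|\varphi|=O(S^5)$.
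\end{lemma}

\begin{proof}
We may assume that the graphs are not circles, and erase the vertices of valence two. Identify both groups with $F$ by the given isomorphism, and let $T,T'$ be the universal covers.

\emph{Step 1: the core.} Each oriented edge of $T$ or $T'$ points towards a clopen subset of $\partial F$. Order the oriented edges of both trees by strict inclusion of these subsets. Say that an edge $e$ of $T$ \emph{crosses} an edge $e'$ of $T'$ if they are incomparable for all orientations. This means that they give the same partition of $\partial F$, or that all four intersections of their sides are non-empty.

Intervals in this order are finite, and edges of the same tree do not cross. Sageev's construction \cite{Sa} therefore gives an $F$-invariant CAT(0) square complex $C\subseteq T\times T'$, which projects onto each tree with connected fibres. It is essentially the core of \cite{Gu}. The hyperplane over the midpoint of $e'$ is a copy of the subtree $T(e')\subseteq T$ formed by the edges crossing $e'$, or is a point if there are none. This subtree is finite because the sides of $e'$ are clopen. The symmetric statements also hold. So $Q=C/F$ is a finite square complex with $\pi_1Q=F$, with projections $p:Q\to\Delta$ and $p':Q\to\Delta'$, and its hyperplanes are embedded trees.

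\emph{Step 2: hyperplanes have few leaves.} If $e'$ gives the same partition as an edge of $T$, then $T(e')$ is that edge. Otherwise, colour $\partial F$ by the two sides of $e'$. Let $v$ be a leaf of $T(e')$, with incident edge $e$. Each direction at $v$ other than $e$ leads to points of a single colour, and both colours occur. The Whitehead graph of $v$ stays connected when $e$ is removed. Hence the axis of a conjugate of some $w_i$ passes through $v$, avoids $e$, and has ends of different colours. The axis of the same element in $T'$ contains $e'$. The axis in $T$ meets $T(e')$ only in $v$, so different leaves give different axes.

Thus $T(e')$ has at most $\max(2,s)$ leaves, where $s$ is the number of times the loops $w'_i$ cross the image of $e'$. In a tree with $l$ leaves, the valences other than two sum to at most $4l$. The valence of a vertex of a hyperplane is the number of sides of squares lying on the corresponding edge of $Q$. Call an edge \emph{singular} if this number is not two. Summing over all hyperplanes of both kinds, we find that $O(S)$ sides of squares lie on singular edges.

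\emph{Step 3: the surface.} Each $w_i$ preserves a combinatorial geodesic in $C$ \cite{Ha}. Its projections to $T$ and $T'$ do not backtrack, so they run along the axes. Hence $w_i$ is represented by an edge loop of $Q$ whose length is the sum of its lengths in $\Delta$ and $\Delta'$. Let $Z$ be the union of these loops and the singular edges. Then $O(S)$ sides of squares lie on $Z$.

Glue the squares of $Q$ along the edges not in $Z$, and remove small discs around the interior vertices. This gives a compact surface $M$. The two kinds of hyperplanes give two systems of disjoint arcs in $M$; there are no closed curves, since hyperplanes are trees. The ends of these arcs are the midpoints of the sides lying on $Z$, so there are $O(S)$ arcs. Apply the theorem of \cite{MSTW} to each component of $M$. The resulting homeomorphism extends to a homeomorphism $\psi$ of $Q$ fixing $Z$ pointwise.

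Let $\mathfrak a$ be the union of the hyperplanes over $\Delta$, and $\mathfrak b$ the $\psi$-image of the union of those over $\Delta'$. They meet in $O(S^4)$ points, so $\mathfrak b\smallsetminus\mathfrak a$ has $O(S^4)$ components. The isomorphism $\varphi=(p'\psi^{-1})_*p_*^{-1}$ takes each $w_i$ to a conjugate of $w_i'$, because $\psi$ fixes $Z$.

Since $p$ has connected fibres, the components of $Q\smallsetminus\mathfrak a$ correspond to the vertices of $\Delta$. Within one of them, any two points can be joined by a path crossing each component of $\mathfrak b\smallsetminus\mathfrak a$ at most once. A basis loop of $\Delta$ has at most $2S$ edges. So it lifts, up to homotopy, to a loop in $Q$ crossing $\mathfrak b$ at most $O(S^5)$ times. This bounds the length of its image under $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{white}]
Discard the trivial words, and regard the $w_i$ as immersed loops in the rose. We construct graphs $\Delta\subseteq\Delta^+$, a homotopy equivalence from $\Delta^+$ to the rose taking each edge to an edge or a vertex, and lifts of the loops, of the same length, whose union is $\Delta$. Start with $\Delta^+$ equal to the rose, and apply the following moves.

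If the Whitehead graph of $v\in\Delta$ is disconnected, split $v$ into two vertices accordingly, and join them by a new edge of $\Delta^+\smallsetminus\Delta$. If it is connected with a cut vertex $e$, divide the components of the complement of $e$ into two non-empty classes. Split $v$ and $e$ accordingly, keeping the far end of $e$ as one vertex. This is the inverse of a fold which is a homotopy equivalence. In both cases, the edges of $\Delta^+\smallsetminus\Delta$ at $v$ may be attached to either new vertex, and the loops lift.

Each move adds a vertex to $\Delta$, which has at most $S$ vertices and edges. So we reach an irreducible family, and $\Delta^+$ has at most $2S+r$ edges. Choose a maximal tree of $\Delta^+$ extending a maximal forest of $\Delta$. Then $\pi_1\Delta^+=F_0*F_1*\dots*F_s$, where $F_1,\dots,F_s$ come from the components of $\Delta$. The isomorphism $\xi:\pi_1\Delta^+\to F_r$ has $|\xi|\leqslant2(2S+r)$. Do the same for $(w_i')$, obtaining $F_j'$ and $\xi'$.

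By Whitehead's lemma, the given automorphism maps each $F_j$, $j\geqslant1$, into a conjugate of some $F'_{j'}$, $j'\geqslant1$. The symmetric statement holds for its inverse. As free factors are malnormal, it matches these factors, and the loops in them, up to conjugacy. In particular $F_0$ and $F_0'$ have the same rank. Apply Lemma \ref{core} to each matched pair, and map the basis of $F_0$ to that of $F_0'$. This gives an isomorphism $\eta$ with $|\eta|=O(S^5)$. By Lemma \ref{inverse}, $\varphi=\xi'\eta\,\xi^{-1}$ satisfies the bound.
\end{proof}

\section{Elimination process: periodic segments}\label{s:per}

In this section and the next, $G$ is a group without involutions, $T$ is a $k$-acylindrical $G$-tree, $\rho:\pi\to G$ is a homomorphism, and $f$ is a map of $K$ to $T$. Put
\[E=16k\cdot5^{6m}.\]
Call $f$ \emph{aperiodic} if no segment $f(\varepsilon)$ overlaps the axis of a hyperbolic element $g$ in length $E\ell(g)$ or more.

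\begin{prop}\label{period}
Suppose that $f(\varepsilon_0)$ overlaps the axis of $g$ in length at least $E\ell(g)$. Then there are a track $\sigma$ with dual tree $T_\sigma$, a homomorphism $\rho':\pi\to G$, and a $\rho'$-equivariant map $f'$ of $K$ to $T$, such that:
\begin{enumerate}
\item $\sigma$ misses all edges of length at most $k$, and its weight is less than that of $f$;
\item no edge is longer for $f'$ than for $f$, and $\varepsilon_0$ is shorter;
\item on each subgroup elliptic in $T_\sigma$, $\rho'$ is $\rho$ followed by a conjugation;
\item if $\pi=G$, $\rho$ is the identity, and $T_\sigma$ is not a non-trivial free splitting, then $g$ is elliptic in $T_\sigma$ and $\rho'$ is an automorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be the axis of $g$. Its stabilizer acts on it faithfully and without reflections, so it is an infinite cyclic group $\langle u\rangle$. Put $t=\ell(u)$ and $D=t+k\leqslant2kt$. Call the $G$-translates of $L$ \emph{lines}. Distinct lines overlap in length at most $D$. Indeed, a longer overlap of $L$ and $hL$ makes $u^{-1}hu^{\pm1}h^{-1}$ fix a segment of length greater than $k$, which forces $hL=L$.

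\emph{Rounding.} A line meets at most two legs of a tripod in non-degenerate segments. Call it \emph{exceptional} for the tripod if it meets two legs in this way, one of them in length greater than $D$. A tripod has at most three exceptional lines, since they all pass through its centre. The $m$ triangles thus give at most $6m$ lengths $a$ of intersections of exceptional lines with legs.

Let $a_0\geqslant Et$ be the length of $f(\varepsilon_0)\cap L$. By Dirichlet's theorem there is an integer $1\leqslant b\leqslant5^{6m}$ such that, for $\lambda=b/a_0$, each of the numbers $\lambda a$ is within $1/5$ of an integer. Note that $\lambda D\leqslant1/8$. For any $a\geqslant0$, let $y(a)$ be the integer nearest to $\lambda a$. Then $y(a_0)\geqslant1$. If $y(a)>0$, then $a\geqslant4D$ and $t\,y(a)\leqslant a/4$.

Suppose that a line meets two legs of a tripod in lengths $a,a'$. Then
\begin{equation}\label{add}
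y(a+a')=y(a)+y(a').
\end{equation}
This is clear if $a$ or $a'$ is zero. It follows from the choice of $\lambda$ if the line is exceptional. In the remaining case all three terms vanish.

\emph{The track.} Let $\varepsilon$ be an edge of $\tilde K$. Consider the lines meeting $f(\varepsilon)$ in a length $a$ with $y(a)>0$. Their intersections with $f(\varepsilon)$ become disjoint when length $D$ is removed from each end. In each of these shortened segments choose $y(a)$ non-overlapping subsegments of length $t$. For each subsegment put a point on $\varepsilon$, in the same order, labelled by its line. Do this equivariantly.

By \eqref{add}, the sequence of labels on a side of a triangle is the sequence determined in the same way by the first leg, followed by the reverse of that determined by the second leg. So the points can be joined by disjoint arcs cutting off the corners, each joining points with the same label. Lines have a $G$-invariant orientation, which makes the resulting graph two-sided. Let $\sigma$ be the track through a point of $\varepsilon_0$ labelled $L$. Statement (1) is clear.

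\emph{The twist.} Let $p_1,\dots,p_s$ be the points of the lifts of $\sigma$ on an oriented edge $\varepsilon$, in order. Let $u_i$ generate the stabilizer of the label of $p_i$ and translate against the direction of $\varepsilon$. Put $c(\varepsilon)=u_1\cdots u_s$. The element $u_i$ depends only on the oriented edge of $T_\sigma$ being crossed. So $c$ extends to pairs of vertices of $T_\sigma$, and hence of $\tilde K$, with
\[c(x,y)c(y,z)=c(x,z),\qquad c(hx,hy)=\rho(h)c(x,y)\rho(h)^{-1}.\]
Fix $x_0$, and define
\[\rho'(h)=c(x_0,hx_0)\rho(h),\qquad f'(x)=c(x_0,x)f(x).\]
Then $\rho'$ is a homomorphism and $f'$ is $\rho'$-equivariant. If $h$ fixes a vertex $v$ of $T_\sigma$, then $\rho'(h)=c(x_0,v)\rho(h)c(x_0,v)^{-1}$. This proves (3).

The element $u_i$ takes the end of the $i$th chosen subsegment to its beginning. Delete these subsegments from $f(\varepsilon)$, and translate the remaining pieces by $1,u_1,u_1u_2,\dots$. If $\varepsilon$ runs from $x$ to $y$, we obtain a path from $f(x)$ to $c(\varepsilon)f(y)$ of length $|\varepsilon|-st$. This proves (2).

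In (4), the case of a global fixed vertex follows from (3). Otherwise an edge $e$ of $T_\sigma$ labelled $L$ has a non-trivial stabilizer $\langle u^j\rangle$. Then $u$ fixes a vertex $v$ of $T_\sigma$, and so does $g$. Every edge fixed by $u^j$ is labelled $L$, hence lies in the $\langle u\rangle$-orbit of $e$, and so is at the same distance from $v$ as $e$. Since $u^j$ fixes the path from $v$ to $e$, the edge $e$ is incident to $v$. Thus $u$ lies in a vertex group of the one-edge splitting $T_\sigma$ and centralizes the edge group. Up to conjugation, $\rho'$ is the Dehn twist by $u^{\pm1}$ along this edge, which is an automorphism.
\end{proof}

\begin{cy}\label{root}
Let $\pi=G$ be freely indecomposable modulo $\cH$, and let $T$ be modulo $\cH$. If $x\in X$ is hyperbolic in $T$ and $x=g^j$, then $|j|<E$.
\end{cy}

\begin{proof}
Choose $f$ so that the marked loops have length zero and $o_0$ goes to the axis of $x$. If $|j|\geqslant E$, apply Proposition \ref{period} to the loop $x$. By (1), $T_\sigma$ is modulo $\cH$. By (4) and (3), $\rho'(x)$ is conjugate to $x$. By (2), it moves a vertex by less than $\ell(x)$, a contradiction.
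\end{proof}

\section{Elimination process: folding}\label{s:fold}

We write $B(n,k)$ for a bound of the form $k^{O(n^2)}2^{O(n^3)}$.

\begin{prop}\label{fold}
Suppose that $f$ is aperiodic and that the marked loops have length at most $k$. Then there is a finite connected graph $\Gamma$ of rank $O(n)$, containing the subdivided marked loops and, for each triangle $\tau$, a loop $r_\tau$ with at most $6k$ edges. There are also homomorphisms $\alpha,\beta:\pi_1K^{(1)}\to\pi_1\Gamma$ and $\rho_\Gamma:\pi_1\Gamma\to G$ such that:
\begin{enumerate}
\item $\rho_\Gamma\alpha$ induces $\rho$, and there is a $\rho_\Gamma$-equivariant map from the universal cover of $\Gamma$ to $T$ taking each edge to an edge or a vertex;
\item $\alpha$ and $\beta$ take $\partial\tau$ to conjugates of $r_\tau$, and each takes the marked loops at $o_i$ to their copies in $\Gamma$, up to a conjugation depending only on $i$;
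\item $|\beta|\leqslant B(n,k)$;
\item if $\rho$ is an isomorphism, then $\alpha$ and $\beta$ induce isomorphisms from $\pi$ to $\pi_1\Gamma/\langle\!\langle r_\tau\rangle\!\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the folds.} Let $\hat K$ be the covering of $K$ with deck group $G$ determined by $\rho$; it may be disconnected. The map $f$ extends to it $G$-equivariantly. Subdivide each edge $\varepsilon$ of positive length into $|\varepsilon|$ unit edges, and call the new vertices \emph{interior}.

Let $c$ be a corner of a triangle of $K$, and $\lambda_c$ the length of the corresponding leg. For $1\leqslant i\leqslant\lambda_c$, the \emph{move} $(c,i)$ identifies the $i$th unit edges of the two sides at $c$, counted from the corner, in all lifts of the triangle. Its \emph{depth} is $\lambda_c-i$. Starting from $\hat K^{(1)}$, perform all moves of depth at least $k$, one at a time, in order of non-increasing depth. The map to $T$ passes to each quotient.

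The move $(c,i)$ comes after $(c,i-1)$, so the two edges involved already have a common origin. Their other ends are interior vertices. Edges of length at most $k$ are not affected. In particular, the marked loops remain circles attached only at the vertices $o_i$.

Consider the graph just after a move of depth $j\geqslant k$. The \emph{window} of an interior vertex $z$ of $\varepsilon$ is the part of $f(\varepsilon)$ within distance $j$ of $f(z)$, with $f(z)$ as a distinguished point. Two vertices identified by a move of depth at least $j$ have the same window, of length greater than $j$. This is because the two sides have the same image from the corner, where both end, to at least distance $j$ beyond these vertices. Hence a non-trivial element fixing a vertex of the current graph would preserve a segment of length greater than $k$. Its square would be trivial, which is excluded.

So $G$ acts freely throughout, and the quotients by $G$ are finite graphs
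\[K^{(1)}=\Gamma_0\to\Gamma_1\to\dots\to\Gamma_s=\Gamma,\]
through whose fundamental groups the homomorphism to $G$ factors. Each arrow is an isomorphism or a Stallings fold. It is surjective on fundamental groups, and it is either a homotopy equivalence or lowers the rank by one. The rank is lowered $O(n)$ times.

In each $\Gamma_i$, the boundary of $\tau$ is freely homotopic to the loop formed by the parts of its sides not yet used in moves at its corners. After a move of depth $j$, each part has at most $2j+2$ edges. At the end each has at most $2k$ edges, and this loop is $r_\tau$. Let $\alpha$ be the composite of the arrows. This gives (1), and (2) for $\alpha$. If $\rho$ is injective, then all the surjections between the groups $\pi_1\Gamma_i/\langle\!\langle\partial\tau\rangle\!\rangle$ are isomorphisms. This gives (4) for $\alpha$.

\emph{Step 2: the relators stay short.} Consider $\Gamma_i$ after a move of depth $j$. Let $z\ne z'$ be interior vertices of an edge $\varepsilon$ of $\hat K$ with the same image in $\Gamma_i$. The unique $g\in G$ for which $gz$ has been identified with $z'$ takes the window of $z$ to that of $z'$. Call $z,z'$ \emph{parallel} if $g$ preserves the direction along $f(\varepsilon)$. Over each vertex of $\Gamma_i$ there are at most two classes of parallel vertices of $\varepsilon$.

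Let $z,z'$ be parallel, at distance $d$. Neither window is cut short by an end of $\varepsilon$, since otherwise $z$ and $z'$ would be at the same distance from that end. If $d\leqslant j$, then $g$ is hyperbolic, $\ell(g)=d$, and its axis contains both windows. Aperiodicity gives $d>2j/E$. This inequality also holds if $d>j$.

Thus a part of a side with at most $2j+2$ edges passes through each vertex of $\Gamma_i$ only $O(E)$ times. So the cyclic word of $\partial\tau$ has length $O(nE)$ in the basis of $\pi_1\Gamma_i$.

Let $\mathbf w$ be the tuple consisting of all $\partial\tau$, all marked loops, and all products $xy$ of two distinct marked loops at the same vertex. In every $\pi_1\Gamma_i$, its total cyclic length is $O(n^2E)=k\,2^{O(n)}$.

\emph{Step 3: replacement.} The folds that lower the rank divide the sequence into $O(n)$ blocks of homotopy equivalences. By Theorem \ref{white}, the isomorphism given by a block can be replaced by one of norm $k^{O(n)}2^{O(n^2)}$ with the same effect on the conjugacy classes in $\mathbf w$. We keep the folds that lower the rank. Each has norm $O(n)$, because the image of a basis loop crosses every edge at most four times. Let $\beta$ be the composite. It satisfies (3) and (4), and agrees with $\alpha$ on the conjugacy classes in $\mathbf w$.

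It remains to check (2) for the marked loops at $o_i$. Their copies in $\Gamma$ are distinct basis elements, up to inversion. In the Cayley tree of $\pi_1\Gamma$, the elements $\beta(x)$ and $\beta(y)$ have translation length one, and $\beta(xy)$ has translation length two. So the axes of $\beta(x)$ and $\beta(y)$ meet. Pairwise intersecting subtrees, finite in number, have a common vertex. Conjugating it to the origin takes each $\beta(x)$ to the copy of $x$.
\end{proof}

We denote by $\Lambda\subseteq\Gamma$ the union of the marked loops and the loops $r_\tau$. It has $O(nk)$ edges.

\section{Effective free decompositions}\label{s:free}

In this section $\pi=G$ has no involutions. The first theorem is a quantitative form of the finiteness of acylindrical splittings up to automorphism \cite{Se,De}.

\begin{theorem}\label{short}\
\begin{enumerate}
\item If $G$ has a non-trivial free splitting modulo $\cH$, then it has one of displacement at most $B(n,1)$.
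\item Let $G$ be freely indecomposable modulo $\cH$, and let $T$ be a $k$-acylindrical $G$-tree. Suppose that for each $i$ some vertex is moved at most $k$ by all elements of $X_i$. Then there is an automorphism $\theta$, acting on each $H_i$ as a conjugation, such that $\|T^\theta\|_X\leqslant B(n,k)$.

More precisely, $G$ and conjugates of the $H_i$ have a presentation of length $O(nk)$, with generating set $Y$, such that $\|T^\theta\|_Y=O(nk)$ and each $x\in X$ has length at most $B(n,k)$ in $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
(2) Consider all automorphisms $\theta$ acting on each $H_i$ as a conjugation, and all maps $f$ to $T^\theta$ with marked loops of length at most $k$. Choose a pair of least weight, and rename $T^\theta$ as $T$. Then $f$ is aperiodic. Otherwise Proposition \ref{period} gives a tree $T_\sigma$ modulo $\cH$, which cannot be a non-trivial free splitting, and hence a pair of smaller weight.

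Apply Proposition \ref{fold}, and identify $G$ with $\pi_1\Gamma/\langle\!\langle r_\tau\rangle\!\rangle$ by $\beta$. Let $Y$ be the basis of $\pi_1\Gamma$. The action given by $\rho_\Gamma$ is $T^\theta$, where $\theta$ is induced by $\rho_\Gamma\beta$. This automorphism acts on each $H_i$ as a conjugation.

Every edge of $\Gamma$ outside $\Lambda$ defines a free splitting of $G$ modulo $\cH$, which must be trivial. So all such edges separate $\Gamma$, and at most one component of $\Lambda$ carries a non-trivial subgroup of $G$. Take the base point in that component. Each element of $Y$ is either trivial in $G$ or represented by a loop in this component with $O(nk)$ edges. Hence $\|T^\theta\|_Y=O(nk)$.

(1) Among the non-trivial free splittings modulo $\cH$ and the maps to them with marked loops of length zero, choose a pair of least weight. Take $k=1$. The map is again aperiodic, since in Proposition \ref{period} either $T_\sigma$ or $f'$ would give a smaller pair. Apply Proposition \ref{fold} and identify the groups by $\beta$. If an edge outside $\Lambda$ defines a non-trivial free splitting, its displacement with respect to $Y$ is at most two. Otherwise the argument for (2) applies.
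\end{proof}

\begin{theorem}\label{grushko}
With an oracle for the word problem, a Grushko decomposition of $G$ modulo $\cH$ can be found in time $2^{\poly(n)}$. The factors, with the conjugates of members of $\cH$ in them, are given by presentations of length $\poly(n)$. Their generators are words of length $2^{\poly(n)}$ in $X$.
\end{theorem}

\begin{proof}
Suppose that $G$ splits freely modulo $\cH$. By Theorem \ref{short}(1) and Section \ref{ss:pat}, some track $\sigma$ of weight $2^{O(n^3)}$, missing the marked loops, gives a non-trivial free splitting. There are $2^{O(n^4)}$ candidates. For each we test whether its group is trivial and, if it separates, whether the groups of both sides are non-trivial.

Having found $\sigma$, cut $K$ along it and collapse each of the two copies of $\sigma$ to a point. By \eqref{vertex}, the components have the vertex groups as fundamental groups. Each triangle of $K$ leaves one triangle and some bigons. After collapsing maximal trees we have presentations with at most $m$ relators of length three, the others being shorter.

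Relators of length at most two can be eliminated without lengthening any other; here $x^2=1$ implies $x=1$. The marked subgroups are still generated by sets of generators. A generator that is not marked and occurs in no relator splits off as a free factor.

Now repeat with each vertex group. By Grushko's theorem the rank drops, so there are $O(n)$ repetitions in all. The number of marked generators never grows. The number of triangles grows only by the two triangles per marked generator used to build $K$. So all presentations have length $O(n^2)$. Each repetition multiplies the lengths of the generators, as words in $X$, by at most $2^{\poly(n)}$.
\end{proof}

\section{Effective construction of JSJ decompositions}\label{s:jsj}

In this section $\pi=G$ is torsion-free, freely indecomposable modulo $\cH$, and CSA, which means that its maximal abelian subgroups are malnormal. We use two facts from \cite{GL}.

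\medskip
(J1) \cite[Theorem 9.5 and its proof]{GL}. There is a JSJ tree $T_a$. Its collapsed tree of cylinders $T^*$ is a $2$-acylindrical $\cA$-tree dominated by $T_a$, and the two trees have the same non-abelian vertex groups. Each of these is either universally elliptic or QH in both trees. A QH group is the fundamental group of a compact hyperbolic surface $\Sigma$. Incident edge groups and conjugates of the $H_i$ meet it in subgroups of boundary subgroups, and every boundary subgroup contains a non-trivial intersection of this kind.

\smallskip
(J2) \cite[Section 5.1]{GL}. Let $\pi_1\Sigma$ act on a tree with cyclic edge groups, elliptic boundary subgroups and no global fixed vertex. Then the minimal subtree is dual to a family of disjoint simple closed geodesics.
\medskip

By (J1), boundary subgroups are universally elliptic. So are the edge groups of $T^*$, since by the construction of the tree of cylinders each edge has an end with non-abelian group. Below, ``QH'' refers only to groups that are not universally elliptic.

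\subsection{Short JSJ trees and short test trees}

\begin{prop}\label{test}\
\begin{enumerate}
\item Some JSJ tree has displacement at most $2^{\poly(n)}$.
\item Every element that is not universally elliptic is hyperbolic in some $\cA$-tree of displacement at most $2^{\poly(n)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Cut each QH surface along disjoint two-sided simple closed curves into pairs of pants and M\"obius bands. By (J2), the surface is not itself a pair of pants. Let $T'$ be the corresponding refinement of $T^*$. It is $2$-acylindrical. Indeed, a non-trivial element fixing a new edge fixes at most two edges, and a non-trivial boundary element fixes just one vertex of the tree inserted at a QH vertex.

Apply Theorem \ref{short}(2) to $T'$. The automorphism $\theta$ preserves $\cA$ and the conjugacy classes of the $H_i$, so we may replace $T_a,T^*,T'$ by their twists. It suffices to prove the bounds for the generating set $Y$. Thus we may assume that $\|T'\|_X=O(n)$, and that the resolution of $T'$ is dual to a pattern $P$ of weight $\poly(n)$.

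Let $T_0$ be dual to the pattern $P_0\subseteq P$ of tracks lying over edges of $T^*$. Its edge groups are universally elliptic. So $T_a$ dominates $T_0$, which dominates $T^*$. A non-abelian subgroup fixes at most one vertex of an $\cA$-tree. Hence the non-abelian vertex groups of $T_0$ are those of $T^*$. All vertex groups of $T_0$ are finitely generated.

\emph{QH vertices.} Let $\gamma$ be one of the cutting curves. Some track of $P$ over the corresponding edge has a non-trivial group, as otherwise these tracks would give a non-trivial free splitting modulo $\cH$. So some word $h$ of length $\poly(n)$ is conjugate to $\gamma^j$ with $j\ne0$. Add $h$ to the generators.

The pieces adjacent to $\gamma$ form a four-holed sphere, a one-holed torus, a one-holed Klein bottle or a two-holed projective plane. In each case some two-sided simple closed curve $\delta$ crosses $\gamma$ essentially, a bounded number of times. The splitting $T_\delta$ of $G$ along $\delta$ is cyclic, modulo $\cH$, and $2$-acylindrical. By Corollary \ref{root}, $|j|\leqslant2^{\poly(n)}$. So the translation length of $h$ in $T_\delta$ is positive and at most some $k=2^{\poly(n)}$.

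Apply Theorem \ref{short}(2) to $T_\delta$, with this $k$ and the family $\cH\cup\{\langle h\rangle\}$. The automorphism preserves the conjugacy class of $h$. We obtain a cyclic tree $T_\gamma$ modulo $\cH$, of displacement $2^{\poly(n)}$, in which $\gamma$ is hyperbolic.

Let $g$ be a non-peripheral element of a QH group, elliptic in $T'$. Then $g$ is carried by one of the pieces. If a power of $g$ is conjugate to a power of a cutting curve $\gamma$, then $g$ is hyperbolic in $T_\gamma$. Otherwise $g$ is non-peripheral in a pair of pants, which has some cutting curve $\gamma$ on its boundary. By (J2), the action of the QH group on $T_\gamma$ is dual to geodesics, one of which crosses $\gamma$. It meets the pants in an essential arc, and every non-peripheral closed geodesic in the pants crosses such an arc. So again $g$ is hyperbolic in $T_\gamma$.

\emph{Abelian vertices.} Let $v$ be a vertex of $T_0$ with abelian group $G_v$. Let $W_v$ be the group of homomorphisms $\chi:G_v\to\mathbb Z$ that vanish on the incident edge groups and on the marked loops in $K_v$. If $\cA$ is the class of cyclic groups and $G_v$ has rank greater than two, put $W_v=0$ instead.

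For $0\ne\chi\in W_v$, replace $v$ by a line on which $G_v$ acts through $\chi$. This gives an $\cA$-tree $T_\chi$. Conversely, if $g\in G_v$ is hyperbolic in an $\cA$-tree, then $G_v$ translates along its axis by some $\chi\in W_v$ with $\chi(g)\neq0$. So $g\in G_v$ is universally elliptic exactly when all of $W_v$ vanishes on it.

By \eqref{vertex}, a non-zero $W_v$ consists of the classes of the integral cocycles on $K_v$ that vanish on the boundary tracks and the marked loops. The complex $K_v$ has $\poly(n)$ cells, each with at most six sides. By Cramer's rule, $W_v\otimes\mathbb Q$ is spanned by classes $\chi$ of such cocycles with values at most $2^{\poly(n)}$. A primitive of the cocycle is constant on each lifted boundary track. Attach the corresponding edge of $T_0$ to the line at that value. Each generator crosses $\poly(n)$ edges of the subdivided complex, so $T_\chi$ has displacement $2^{\poly(n)}$.

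An element elliptic in $T_0$, $T'$, all $T_\gamma$ and all these $T_\chi$ is therefore universally elliptic. This proves (2).

For (1), refine $T_0$ in this way at all vertices for which $W_v$ has rank one, and call the result $J$. It has displacement $2^{\poly(n)}$. The new edge groups $\ker\chi$ are universally elliptic. It remains to see that $J$ dominates $T_a$. The only vertex groups in doubt are the groups $G_v$ with $W_v$ of rank at least two. If such a group were not elliptic in $T_a$, it would translate along a line by some $\chi\in W_v$. Then $\ker\chi$ would fix an edge of $T_a$ and be universally elliptic. All of $W_v$ would vanish on $\ker\chi$, contradicting the assumption on the rank.
\end{proof}

\subsection{Recognizing a JSJ tree}

\begin{theorem}\label{jsj}
Let $G$ be a finitely presented torsion-free CSA group, freely indecomposable modulo $\cH$. Then $G$ has a cyclic {\rm[}abelian{\rm]} JSJ tree modulo $\cH$ of displacement at most $2^{\poly(n)}$. With an oracle for the relation problem, a JSJ decomposition, with presentations of its vertex and edge groups, can be computed in time polynomial in $2^{\poly(n)}$ and in the length of the oracle's answers.
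\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{test}(1). Choose $N=2^{\poly(n)}$ so that the trees in Proposition \ref{test} have resolutions of weight at most $N$. There are at most $(N+1)^{O(n)}$ patterns of weight at most $N$ missing the marked loops. The oracle decides whether given elements commute and, if so, whether they generate a cyclic group. So we can list those patterns whose dual trees are $\cA$-trees.

We can decide whether a word $g$ is elliptic in a listed tree. The word gives an edge path from the base vertex $v$ to $gv$. Equality of two of its edges is a question of membership in an abelian edge group, which the oracle answers. Cancelling backtracks, we find $d(v,gv)$ and likewise $d(v,g^2v)$. The element $g$ is elliptic exactly when $d(v,g^2v)\leqslant d(v,gv)$. A finitely generated subgroup is elliptic exactly when its generators and their pairwise products are.

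Keep the listed trees whose edge groups are elliptic in every listed tree. A resolution dominates the tree it resolves, so Proposition \ref{test}(2) shows that these edge groups are universally elliptic. Among the trees kept is the resolution of a JSJ tree, which is again a JSJ tree and dominates all the others. Choose any tree kept that dominates all the others. It is a JSJ tree.

The oracle gives presentations of the edge groups, and then \eqref{vertex} gives presentations of the vertex groups; exponents are written in binary. To make the action minimal, repeatedly delete vertices of valence one whose group equals the edge group.
\end{proof}

The algorithm also identifies the rigid vertex groups: they are those elliptic in all listed trees.

\section{Algorithms over fully residually free groups}\label{s:frf}

\begin{lemma}\label{relations}
Let $G$ be a fully residually free group given by a presentation of length $n$. The relation problem for $s$ words of length at most $N\geqslant n+2$ can be solved in time $(sN)^{\poly(n)}$.
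\end{lemma}

\begin{proof}
A word $w$ is non-trivial in $G$ exactly when it is non-trivial under some representation in $SL_2(\mathbb R)$. This is an existential sentence over $\mathbb R$ with $O(n)$ variables and polynomials of degree at most $N$. It can be written down and decided in time $N^{O(n)}$ \cite{Re}.

Let $g_0,\dots,g_d$ be commuting words of length at most $N$, generating a free abelian group $A$. Consider the variety of tuples $(\rho,v,v^*,\lambda)$ such that
\[\rho\in\operatorname{Hom}(G,SL_2(\mathbb C)),\qquad \langle v^*,v\rangle=1,\qquad \rho(g_i)v=\lambda_iv\quad(0\leqslant i\leqslant d).\]
Its projection to the coordinates $\lambda$ lies in the torus $\operatorname{Hom}(A,\mathbb C^*)$. We claim that it is Zariski dense there.

A non-zero regular function on this torus is a linear combination of distinct elements of $A$. Some homomorphism from $G$ to a free group $F$ keeps them distinct, and maps $A$ into a non-trivial cyclic group $\langle z\rangle$. As the representation of $F$ varies, $z$ takes infinitely many eigenvalues. The function becomes a non-zero Laurent polynomial in this eigenvalue, so it does not vanish on the projection. This proves the claim.

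Each $\rho$ gives at most two points $\lambda$. So the rank of $A$ is at most $\dim\operatorname{Hom}(G,SL_2(\mathbb C))\leqslant3n$. Suppose that the rank is exactly $d$. Then the relation lattice is generated by a primitive vector $p$, and the closure of the projection is a hypersurface of degree at least $\max|p_i|$. B\'ezout's inequality gives $|p_i|\leqslant N^{O(n)}$.

Now run through the $s$ given words, keeping an independent set, which has at most $3n$ elements. For each new word, test the $N^{O(n^2)}$ possible vectors $p$ using the word problem. Either we find a relation, or we add the word to the set. The relations found span the relation lattice over $\mathbb Q$. Since $G$ is torsion-free, the lattice is the saturation of their span, which is computable in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fully residually free groups are torsion-free and CSA, and their subgroups are fully residually free. Apply Theorem \ref{grushko}, and then Theorem \ref{jsj} to each factor. There are $2^{\poly(n)}$ questions to the oracles, each of length $2^{\poly(n)}$. Lemma \ref{relations} answers each of them in time $2^{\poly(n)}$.
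\end{proof}

\section{An application to equations in free groups}\label{s:eq}

\begin{theorem}\label{eq}
A solvable system of equations of total length $n$ over a finitely generated free group has a solution of length $2^{O(n^3)}$. The Diophantine problem in a non-abelian free group of finite rank is NP-complete.
\end{theorem}

\begin{proof}
Let $G=F(A)$ act on its Cayley tree $T$, and take $k=1$. Let $\pi$ be generated by the variables and the constants that occur, with the equations as relators. Let $X_1$ be this set of constants, and $\cH=\{\langle X_1\rangle\}$.

Consider the homomorphisms $\rho:\pi\to G$ that are conjugate to solutions, and the $\rho$-equivariant maps with marked loops of length at most one. Choose a pair of least weight. By Proposition \ref{period}(1)--(3) the map is aperiodic, so Proposition \ref{fold} applies.

The map to $T$ labels each edge of $\Gamma$ by a letter or by $1$. The loops $r_\tau$ read trivial words, and the marked loop of a constant $a$ reads $a$. Replace the labels outside $\Lambda$ by $1$. The new labelling defines a homomorphism $\eta:\pi_1\Gamma\to G$ with $|\eta|=O(n)$, which still kills the $r_\tau$.

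Then $\eta\beta$ defines a homomorphism $\pi\to G$ of norm $2^{O(n^3)}$, and there is $g$ with $\eta\beta(a)=gag^{-1}$ for all $a\in X_1$. We may take for $g$ the common vertex of the axes of these elements that is nearest to $1$. Then $|g|\leqslant\max_a|\eta\beta(a)|$. Conjugating by $g$ gives the required solution.

For membership in NP, make all equations of length three. Guess the lengths of the reduced values of the variables, in binary. They determine the amount of cancellation at each corner of each equation, and we check that these amounts are non-negative integers. The cancellations give $O(n)$ pairings of intervals in the set of positions of letters in the values of the generators and their inverses. We take these pairings to be closed under inversion.

Accept if the positions of the constants $a^{\pm1}$ lie in pairwise distinct orbits. This can be checked in polynomial time. The algorithm of Agol, Hass and Thurston \cite{AHT} counts the orbits of interval pairings in time polynomial in their number and in the logarithm of the number of positions. Two positions lie in the same orbit exactly when pairing them leaves the count unchanged.

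The lengths of a solution are accepted, since its letters are constant on orbits. Conversely, if the lengths are accepted, write $a^{\pm1}$ in every position of its orbit, and the empty word in all remaining positions. This gives a solution. Finally, the problem is NP-hard already for quadratic equations \cite{KLMT}.
\end{proof}

\end{document}
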